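\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\pt}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Om}{\overline{\Omega}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Dirichlet problem with H\"older data]{Dirichlet Problem of Quaternionic Monge-Amp\`ere and Hessian Equations with H\"older Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the global Schauder estimate for the quaternionic Monge-Amp\`ere equation. On a strictly pseudoconvex domain with $C^3$ boundary and $C^3$ boundary values, a positive $C^\alpha$ right-hand side gives a solution which is $C^{2,\alpha}$ up to the boundary. The same proof covers the complex Monge-Amp\`ere equation and all real, complex and quaternionic $k$-Hessian equations. This extends to these equations the theorem of Trudinger and Wang \cite{TW} on the real Monge-Amp\`ere equation, under the same regularity assumptions.
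\end{abstract}
\maketitle

\section{Introduction}

The quaternionic Monge-Amp\`ere operator was introduced by Alesker \cite{A1,A2}, and it governs the Calabi problem for HKT metrics \cite{AV}. Its Dirichlet problem is well understood for smooth data. Alesker \cite{A2} solved it on the ball. Zhu \cite{Zhu} solved it on strictly pseudoconvex domains, and on every domain carrying a subsolution. Ma, Zhou and Zhu \cite{MZZ} recently did the same for the quaternionic $k$-Hessian equations. For continuous data there is a continuous weak solution \cite{A2,HL}. In this paper we supply the Schauder theory which lies between these two kinds of results.

We first recall the real and complex cases. Smooth solvability is due to Caffarelli, Nirenberg and Spruck \cite{CNS1,CNS3}, Caffarelli, Kohn, Nirenberg and Spruck \cite{CKNS}, Trudinger \cite{Tr} and Li \cite{Li}, among others. Like the quaternionic proofs, these differentiate the equation twice and use four derivatives of the boundary data. For the real Monge-Amp\`ere equation much less is needed. Caffarelli \cite{Ca} proved the interior $C^{2,\alpha}$ estimate with a $C^\alpha$ right-hand side. Trudinger and Wang \cite{TW} proved the global estimate for uniformly convex $C^3$ domains and $C^3$ boundary values, and Savin \cite{Sav} proved a pointwise version at the boundary. These three works depend on the convexity of the solution, through the geometry of its sections.

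Without convexity less is known. For the complex Monge-Amp\`ere equation with H\"older right-hand side, the interior estimates of \cite{DZZ,YW} assume a bound on the second derivatives or on the Laplacian. There are recent interior estimates for the complex Monge-Amp\`ere equation \cite{CHS} and for the real $2$-Hessian equation \cite{CZZ}. We know of no counterpart of the Trudinger-Wang theorem for any of these equations.

Let $\K$ be $\R$, $\C$ or $\HH$, put $m=\dim_\R\K$ and $N=mn$, and identify the right vector space $\K^n$ with $\R^N$. Let $\mathbf i_0=1,\dots,\mathbf i_{m-1}$ be the standard units of $\K$. To a real symmetric $N\times N$ matrix $X$ we attach the $\K$-Hermitian matrix $\cH(X)$ defined by
\[
\xi^*\cH(X)\xi=\sum_{l=0}^{m-1}X(\xi\mathbf i_l,\xi\mathbf i_l).
\]
Thus $\cH(D^2u)$ is the real, complex or quaternionic Hessian of $u$, up to a constant factor. Let $S_j(X)$ be the $j$-th elementary symmetric function $\sigma_j$ of its eigenvalues. For $\K=\HH$, $S_n$ is the Moore determinant. Fix $2\le k\le n$ and set
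\[
\Gamma=\{X:\ S_1(X)>0,\dots,S_k(X)>0\}.
\]
A function $u\in C^2(\Om)$ is \emph{admissible} if $D^2u\in\Gamma$ on $\Om$. A bounded domain $\Omega$ is \emph{strictly $k$-pseudoconvex of class $C^3$} if it has an admissible defining function $\rho\in C^3(\R^N)$. For $k=n$ this is uniform convexity when $\K=\R$, and strict pseudoconvexity when $\K=\C$ or $\HH$. Our main result is the following.

\begin{thm}\label{main}
Let $\K\in\{\R,\C,\HH\}$, $2\le k\le n$ and $0<\alpha<1$. Let $\Omega\subset\K^n$ be strictly $k$-pseudoconvex of class $C^3$, and let $\varphi\in C^3(\Om)$. Suppose that $f(x,u)$ is positive, nondecreasing in $u$, and of class $C^\alpha$ on compact subsets of $\Om\times\R$. Then the problem
\begin{equation}\label{DP}
\begin{cases}
S_k(D^2u)=f(x,u)&\text{in }\Omega,\\
u=\varphi&\text{on }\pt\Omega
\end{cases}
\end{equation}
has a unique admissible solution, and this solution belongs to $C^{2,\alpha}(\Om)$.
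\end{thm}

The quantities which control $\|u\|_{C^{2,\alpha}(\Om)}$ are listed at the start of Section 3. Taking $k=n$ we obtain:

\begin{cor}\label{cor}
Let $\Omega$ be a strictly pseudoconvex domain of class $C^3$ in $\HH^n$ or $\C^n$, $n\ge2$. Let $\varphi\in C^3(\Om)$, and let $f\in C^\alpha(\Om)$ be positive. Then the quaternionic, respectively complex, Monge-Amp\`ere equation with right-hand side $f$ and boundary values $\varphi$ has a plurisubharmonic solution in $C^{2,\alpha}(\Om)$.
\end{cor}

\begin{rmk}
For $\K=\R$ and $k=n$, Theorem \ref{main} is the theorem of \cite{TW}, with a different proof. To our knowledge all other cases are new. The hypotheses are sharp already in that case: $C^3$ cannot be lowered to $C^{2,1}$ \cite{W2}, and a continuous $f$ does not give bounded second derivatives \cite{W1}. We use the defining function $\rho$ as a barrier throughout, so we do not treat domains which only carry a subsolution.
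\end{rmk}

The main task is to bound $M=\sup|D^2u|$ without differentiating $f$. We compare the equation at two or three points, following the method of Ishii and Lions \cite{IL}. An algebraic inequality turns the concavity of the test function into a \emph{relative} increase of $S_k$, which outweighs the H\"older oscillation of $f$. At the boundary, the double normal derivative behaves like the square of the mixed derivatives. It is therefore enough to show that the relevant mixed derivatives are $o(\sqrt M)$. We do this at distance about $1/M$ from the boundary, where the oscillation of $f$ is a negative power of $M$.

Some other ingredients have known models. Weighted gradient estimates like Lemma \ref{grad} go back to Krylov; see \cite{Zhou}. Rigid motions tangent to the boundary are used in \cite{CNS3}, and estimates of mixed derivatives at a critical scale in \cite{CP}. Lemma \ref{margin} combines Trudinger's choice of a minimum point \cite{Tr} with a scaling like that of Wang \cite{W2}.

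Section 2 contains the linear algebra. In Section 3 we prove the gradient estimate, reduce the second order estimate to the boundary, and treat the mixed derivatives. Section 4 deals with the normal direction. In Section 5 we construct the solution.

\section{Real, complex and quaternionic linear algebra}

We write $a\cdot X=\tr(aX)$, and $|X|$ is the operator norm. The group $G=O(n)$, $U(n)$ or $Sp(n)$ preserves every $S_j$ and is transitive on the unit sphere of $\R^N$. Since $\K$-Hermitian matrices have real eigenvalues (see \cite{A1} for $\K=\HH$), the polynomial $S_k$ is hyperbolic. Hence the following applies.

\begin{thm}[G\aa rding \cite{Ga}]\label{garding}
$\Gamma$ is an open convex cone, and $F=S_k^{1/k}$ is concave on it. For $Y\in\Gamma$ and any $Z$ there are real numbers $\lambda_j$ with
\[
S_k(Y+tZ)=S_k(Y)\prod_{j=1}^k(1+t\lambda_j),
\]
and $Z\in\overline\Gamma$ if and only if all $\lambda_j\ge0$.
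\end{thm}

Nonnegative matrices belong to $\overline\Gamma$. Let $\Gamma^*=\{a: a\cdot X\ge0\text{ for all }X\in\Gamma\}$. This cone contains $I$ and the derivatives $F'(Y)$, $Y\in\Gamma$.

The next lemma is what replaces differentiation of the equation.

\begin{lem}\label{gain}
Let $Y\in\Gamma$ and $X=Y+P+sZ_0$, where $P\ge0$, $s\ge0$, $Z_0-\frac12I\in\Gamma$ and $|Z_0|\le C$. Let $a\in\Gamma^*$ and $p\in\R^N\setminus\{0\}$ satisfy $p\otimes p\le a$. Then
\[
\frac{S_k(X)}{S_k(Y)}\ge1+c\,\frac{\max\{P(p,p),\,(X-Y)(p,p)\}}{a\cdot Y},
\]
where $c>0$ depends only on $C$.
\end{lem}

\begin{proof}
Apply Theorem \ref{garding} to $Z=X-Y\in\overline\Gamma$, and let $\lambda$ be the largest $\lambda_j$. Then $S_k(X)\ge(1+\lambda)S_k(Y)$. The numbers attached to $\lambda Y-Z$ are $\lambda-\lambda_j\ge0$. So $\lambda Y-Z\in\overline\Gamma$, and $\lambda\ge a\cdot Z/a\cdot Y$. Finally
\[
a\cdot Z\ge P(p,p)+\tfrac s2\tr a\ge P(p,p)+\tfrac s2|p|^2,
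\]
and the right side is at least $c\max\{P(p,p),Z(p,p)\}$.
\end{proof}

For a unit vector $\nu$ let $V_\nu=(\nu\K)^\perp$, and let $X^\nu$ be the restriction of the form $\cH(X)$ to $V_\nu$. The determinant is affine in each diagonal entry, so
\begin{equation}\label{affine}
S_j(X+t\,\nu\otimes\nu)=S_j(X)+t\,\sigma_{j-1}(X^\nu).
\end{equation}
Let $\Gamma'$ be the cone of Hermitian forms on $V_\nu$ with $\sigma_1,\dots,\sigma_{k-1}>0$. Put
\[
\mu(X,\nu)=\sup\{s:\ (X-sI)^\nu\in\Gamma'\}.
\]
As a function of $X$, this is concave, nondecreasing and homogeneous of degree one, and $\mu(X+sI,\nu)=\mu(X,\nu)+s$. It depends only on the restriction of $X$ to $V_\nu$.

\begin{lem}\label{alg}
{\rm(a)} If $X\in\Gamma$, then $\mu(X,\nu)>0$. In particular $F'(X)$ is positive definite, and the orthogonal projection $\Pi_V$ onto any $\K$-hyperplane $V$ belongs to $\Gamma^*$.

{\rm(b)} As $t\to\infty$, the matrix $X+t\,\nu\otimes\nu$ enters $\Gamma$ and $S_k(X+t\,\nu\otimes\nu)\to\infty$, uniformly for $|X|\le C$ and $\mu(X,\nu)\ge c>0$.

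{\rm(c)} If $X\in\Gamma$ and $|X^\nu|\le C$, then $S_k(X)\le C'(1+|X|)\,\mu(X,\nu)$.
\end{lem}

\begin{proof}
If $X-\varepsilon I\in\Gamma$, then letting $t\to\infty$ in \eqref{affine} gives $(X-\varepsilon I)^\nu\in\overline{\Gamma'}$. This proves (a), since $\Pi_{V_\nu}\cdot X=\sigma_1(X^\nu)$ and $k\ge2$. Part (b) is immediate from \eqref{affine}.

For (c), average $X$ with its image under the element of $G$ which is $I$ on $V_\nu$ and $-I$ on $\nu\K$. By concavity,
\[
S_k(X)\le(\nu^*\cH(X)\nu)\,\sigma_{k-1}(X^\nu)+\sigma_k(X^\nu).
\]
The Newton-Maclaurin inequalities give $\sigma_k(X^\nu)\le C\sigma_{k-1}(X^\nu)$. Also $\sigma_{k-1}(X^\nu)\le C\mu(X,\nu)$, because $\sigma_{k-1}$ vanishes at $(X-\mu I)^\nu$.
\end{proof}

We end this section with the only case of the smooth theory that we use. See \cite{CNS3,Tr} for $\K=\R$, \cite{CKNS,Li,CP} for $\K=\C$, and \cite{Zhu,MZZ} for $\K=\HH$.

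\begin{thm}\label{smooth}
If $\Omega$ is smooth and strictly $k$-pseudoconvex, $\varphi$ is smooth and $f$ is a positive constant, then \eqref{DP} has an admissible solution in $C^\infty(\Om)$.
\end{thm}

\section{$C^1$ estimates and partial $C^2$ estimates}

In this section and the next, $\rho$, $\varphi$ and $f$ are smooth, $\varphi$ is defined on $\R^N$, and $u\in C^\infty(\Om)$ is an admissible solution of \eqref{DP}. We put
\[
w=u-\varphi,\qquad \psi(x)=f(x,u(x)),\qquad M=\sup_\Omega|D^2u|.
\]
The positive constants $c,C$ may depend on the following quantities only:
\begin{itemize}
\item $n$, $\alpha$ and the $C^2$ geometry of $\Omega$;
\item the $C^3$ norms of $\rho$ and $\varphi$ near $\Om$, and a modulus of continuity of their third derivatives;
\item lower bounds for $|\nabla\rho|$ on $\pt\Omega$ and for the distance from $D^2\rho$ to $\pt\Gamma$;
\item the infimum and the $C^\alpha$ norm of $f$ on the bounded range given by \eqref{c0} below.
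\end{itemize}

Fix $A$ so large that $AD^2\rho-3I\in\Gamma$ near $\Om$, that $\varphi-A\rho$ is superharmonic, and that $\varphi+A\rho$ is admissible with $S_k>\sup_xf(x,\max_{\Om}\varphi)$. Since $\Delta u>0$, comparison gives
\begin{equation}\label{c0}
|w|\le-A\rho\qquad\text{on }\Om.
\end{equation}

Let $d$ be the signed distance to $\pt\Omega$, positive in $\Omega$, and let $\nu=\nabla d$. In a fixed collar $\{|d|\le s_0\}$, the function $d$ has the same $C^3$ control as $\rho$.

By a motion $x\mapsto x_0+Rx$ with $R\in G$, any boundary point can be moved to the origin so that $\nu(0)=e_N$, the real unit vector of the last coordinate. We then call it the \emph{base point}. We write $x=(x',x'')\in\K^{n-1}\times\K$, with corresponding projections $\Pi'$ and $\Pi''$. We set
\[
W=-A\rho+|x|^2,\qquad Z_0=-D^2W-\tfrac12I.
\]
Then $W$ is comparable to $d+|x|^2$ on $\Om$, and $Z_0$ satisfies the hypothesis of Lemma \ref{gain}. Since $\nabla'\rho(0)=0$, we have $|\nabla'\rho|+|\nabla'W|\le C|x|$.

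Finally, put
\[
\theta=\alpha/5,\qquad\omega(t)=2t-t^{1+\theta}\quad(0\le t\le1).
\]
Thus $t\le\omega(t)\le2t$, $\frac12\le\omega'\le2$, and $\omega''(t)=-\theta(1+\theta)t^{\theta-1}$.

\medskip\noindent{\bf Step 1\ \ A weighted gradient estimate.}

\begin{lem}\label{grad}
For every base point and all $x,y\in\Om$,
\[
|w(y)-w(x)|\le C\Big(\sqrt{W(x)+W(y)}\;|y-x|+|y''-x''|\Big).
\]
In particular, $u$ is Lipschitz and $\psi$ is $C^\alpha$, with controlled norms.
\end{lem}

\begin{proof}
Write $\xi=y-x$, $h=|\xi|$ and $z=(x+y)/2$. By \eqref{c0},
\begin{equation}\label{triv}
|w(y)-w(x)|\le W(x)+W(y)\le2W(z)+Ch^2.
\end{equation}
We shall choose $h_0$ small and then $K$ large so that
\[
\Phi(x,y)=w(y)-w(x)-K\Big(\sqrt{W(z)}\,\omega(h)+\omega(|\xi''|)\Big)\le0
\]
on the compact set $\{x,y\in\Om:\ h\le h_0,\ h^2\le W(z)\}$. This suffices. Indeed, outside this set \eqref{triv} gives the bound $Ch^2$, and both $h^2$ and $W(z)$ are at most $C(W(x)+W(y))$. Until $h_0$ and $K$ are chosen, $c$ and $C$ do not depend on them.

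Suppose that $\Phi$ has a positive maximum. Then $h>0$, and for large $K$, \eqref{triv} shows that $h<h_0$ and $h^2<W(z)$. Since $\rho(z)\le Ch^2$, we have $|z|\le C\sqrt{W(z)}$, and so
\begin{equation}\label{hor}
|\nabla'\rho(z)|+|\nabla'W(z)|\le C\sqrt{W(z)}.
\end{equation}
If $x$ or $y$ lies on $\pt\Omega$, then
\[
|w(y)-w(x)|\le A|\rho(y)-\rho(x)|\le C\big(\sqrt{W(z)}\,h+|\xi''|\big),
\]
and $\Phi\le0$ for large $K$. So both points are interior. Put $X=D^2u(x)$ and $Y=D^2u(y)$, and evaluate $W$ at $z$ from now on.

Translating $x$ and $y$ together and using the concavity of the square root, we get
\[
Y-X\le ChI+sD^2W,\qquad s=\frac{K\omega(h)}{2\sqrt W}\ge cKh.
\]
For large $K$ this means $X=Y+P+sZ_0$ with $P\ge0$. On the other hand $w(y)>w(x)$, so $u(y)\ge u(x)-Ch$. Since $f$ is nondecreasing in $u$,
\begin{equation}\label{err1}
S_k(X)/S_k(Y)\le1+Ch^\alpha.
\end{equation}

\emph{Case 1: $|\xi''|\ge h^{1+\theta}$.} Let $e=\xi/h$. The variation $(x-\lambda e,y+\lambda e)$ fixes $z$ and dilates $\xi$. It gives
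\[
(X-Y)(e,e)\ge cK|\xi''|^{1+\theta}h^{-2}-Ch\ge\tfrac c2K|\xi''|^{1+\theta}h^{-2}.
\]
Varying $y$ alone and using $|\xi''|\le h\le\sqrt W$, we get $\tr Y\le CK/|\xi''|$. Lemma \ref{gain} with $a=I$ yields
\[
S_k(X)/S_k(Y)\ge1+c|\xi''|^{2+\theta}h^{-2}\ge1+ch^{4\theta}.
\]

\emph{Case 2: $|\xi''|<h^{1+\theta}$.} Let $e=(\xi'/|\xi'|,0)$. We use only variations which fix $\xi''$. The second derivative of $\omega(|\xi|)$ in the direction $e$ is
\[
\omega''(h)\frac{|\xi'|^2}{h^2}+\omega'(h)\frac{|\xi''|^2}{h^3}\le-ch^{\theta-1}
\]
if $h_0$ is small. So the variation $(x-\lambda e,y+\lambda e)$ gives $(X-Y)(e,e)\ge cK\sqrt W\,h^{\theta-1}$. Varying $y'$ alone and using \eqref{hor}, we get $\Pi'\cdot Y\le CK\sqrt W/h$. Lemma \ref{gain} with $a=\Pi'$ yields $S_k(X)/S_k(Y)\ge1+ch^\theta$.

Since $4\theta<\alpha$, both cases contradict \eqref{err1} when $h_0$ is small.
\end{proof}

\noindent{\bf Step 2\ \ Reduction of the second order estimate to the boundary.}

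\begin{lem}\label{reduce}
There is a controlled constant $\delta_0>0$ with the following property. If
\begin{equation}\label{taylor}
|u(y)-u(x_0)-\nabla u(x_0)\cdot(y-x_0)|\le\delta_0M|y-x_0|^2
\end{equation}
for all $x_0\in\pt\Omega$ and $y\in\Om$, then $M\le C$.
\end{lem}

\begin{proof}
Extend $u$ smoothly to $\R^N$. Consider a point $z$, a unit vector $e$ and numbers $s,t\ge0$ such that $x=z-se$, $z$ and $y=z+te$ all lie in $\Om$. Put $h=s+t$ and $U(\lambda)=u(z+\lambda e)$. Let $D=U[-s,0,t]$ be the second divided difference. It is a smooth function of $(z,e,s,t)$, and it equals $\frac12u_{ee}(z)$ when $h=0$. For $st>0$,
\[
st\,D=\frac th\,u(x)+\frac sh\,u(y)-u(z).
\]
We maximize
\[
D+S(s^\theta+t^\theta),\qquad S=\frac{M}{8N(\operatorname{diam}\Omega)^\theta},
\]
over this compact set of configurations. Since $\Delta u>0$, we have $\max u_{ee}\ge M/N$. Hence at the maximum
\begin{equation}\label{Dlarge}
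D\ge M/(4N).
\end{equation}

We first show that the three points are interior. Interpolate between \eqref{taylor} and $|D^2u|\le M$, using steps of length $c\sqrt{\delta_0}\,|y-x_0|$ in an interior cone. This gives
\[
|\nabla u(y)-\nabla u(x_0)|\le C\sqrt{\delta_0}\,M|y-x_0|\qquad(x_0\in\pt\Omega,\ y\in\Om).
\]
Any two points of $\Om$ are joined in $\Om$ by a path of length at most $C$ times their distance. So if one of $x,z,y$ is a boundary point $x_0$, then both first divided differences $U[-s,0]$ and $U[0,t]$ are within $C\sqrt{\delta_0}Mh$ of $u_e(x_0)$. Thus $D\le C\sqrt{\delta_0}M$, and the same holds when $h=0$. For small $\delta_0$ this contradicts \eqref{Dlarge}.

Moreover $s,t>0$, because $s^\theta$ and $t^\theta$ have infinite slope at $0$.

Translating the three points together gives
\[
P:=D^2u(z)-Y\ge0,\qquad Y:=\frac th\,D^2u(x)+\frac sh\,D^2u(y)\in\Gamma.
\]
Next we move one point at a time along the line. Let $\ell$ be the quadratic polynomial which agrees with $U$ at $-s,0,t$, so that $\ell''=2D$. For $\lambda$ near $s$, maximality gives
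\begin{align*}
(U-\ell)(-\lambda)&=\lambda(\lambda+t)\big(U[-\lambda,0,t]-D\big)\le-S\lambda(\lambda+t)(\lambda^\theta-s^\theta),\\
(U-\ell)(\lambda-s)&=-\lambda(h-\lambda)\big(U[-s,\lambda-s,t]-D\big)\\
&\ge S\lambda(h-\lambda)\big(\lambda^\theta+(h-\lambda)^\theta-s^\theta-t^\theta\big),
\end{align*}
with equality at $\lambda=s$. Compare second derivatives at $\lambda=s$, note that $(t-s)(s^{\theta-1}-t^{\theta-1})\ge0$, and treat $y$ like $x$. We find
\begin{gather*}
u_{ee}(x)\le2D-S\theta(1+\theta)hs^{\theta-1},\qquad u_{ee}(y)\le2D-S\theta(1+\theta)ht^{\theta-1},\\
u_{ee}(z)\ge2D-S\theta(1-\theta)(ts^{\theta-1}+st^{\theta-1}).
\end{gather*}
Therefore
\[
P(e,e)\ge2S\theta^2(ts^{\theta-1}+st^{\theta-1})\ge cMh^\theta.
\]
Now $\tr Y\le NM$, and $S_k(Y)\ge\min\{\psi(x),\psi(y)\}$ by concavity. So Lemma \ref{gain} with $a=I$ gives $1+ch^\theta\le1+Ch^\alpha$, that is, $h\ge c$. Since $u$ is Lipschitz, $D\le C/h\le C$. By \eqref{Dlarge}, $M\le C$.
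\end{proof}

\noindent{\bf Step 3\ \ Tangential and mixed derivatives at the boundary.}
\medskip

For $\xi\in\pt\Omega$ and $0<s\le s_0$ put
\[
Q(\xi,s)=\frac{w(\xi+s\nu(\xi))}{s},\qquad Q(\xi,0)=\tau(\xi)=w_\nu(\xi).
\]
By \eqref{c0}, $|Q|\le C$. Since $w=0$ on $\pt\Omega$,
\begin{equation}\label{tang}
D^2u=D^2\varphi+\tau D^2d\qquad\text{on the tangent spaces of }\pt\Omega.
\end{equation}
So the pure tangential derivatives are bounded.

The mixed derivatives are the tangential derivatives of $\tau$. To measure them we use, at a base point and for $0<r<1$, the norm
\[
\|\xi\|=\big(|\xi'|^2/r+|\xi''|^2/r^2\big)^{1/2}.
\]

\begin{prop}\label{mixed}
Let $L\ge1$ and $r=L/M$. If $M\ge M_0(L)$, then for every base point
\[
|Q(\xi,s)-Q(0,s)|\le C\|\xi\|\qquad(\xi\in\pt\Omega,\ 0\le s\le cr).
\]
The constants $c$ and $C$ do not depend on $L$.
\end{prop}

\begin{proof}
We may assume that $r$ is small. Fix a smooth map $\nu\mapsto R(\nu)\in G$, defined near $e_N$, with $R(\nu)e_N=\nu$ and $R(e_N)=I$. Near $0$ write $\pt\Omega$ as a graph $\zeta\mapsto\xi(\zeta)$ over $T=e_N^\perp$. Define the motions
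\[
g_\zeta(x)=\xi(\zeta)+R_\zeta x,\qquad R_\zeta=R(\nu(\xi(\zeta))).
\]
They have bounded first and second derivatives in $\zeta$. The function $d\circ g_\zeta-d$ vanishes at $0$ together with its gradient, and its Hessian is $O(|\zeta|)$. Hence
\begin{equation}\label{mismatch}
|d(g_\zeta x)-d(x)|\le C|\zeta||x|^2.
\end{equation}

Write $y=g_\zeta x$, $h=\|\zeta\|$ and $t=W(x)/r$. We claim that for small $\eta$ and then large $K$, both independent of $L$,
\[
\Phi(x,\zeta)=w(y)-w(x)-Kr\,\omega(h)\,\omega(t)\le0
\]
on the compact set $\{x,y\in\Om,\ t\le1,\ h\le\eta\}$. On this set
\[
|x|\le\sqrt r,\qquad|y-x|\le C|\zeta|\le C\sqrt r\,h,\qquad|y''-x''|\le Crh,\qquad W(y)\le Cr.
\]

Suppose that $\Phi$ has a positive maximum, so that $h>0$. The following three cases are excluded when $K$ is large.
\begin{itemize}
\item If $x$ or $y$ lies on $\pt\Omega$, then $|w(y)-w(x)|\le Crht$ by \eqref{c0} and \eqref{mismatch}.
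\item If $t=1$, then $|w(y)-w(x)|\le Crh$ by Lemma \ref{grad}.
\item If $h=\eta$, then $|w(y)|+|w(x)|\le Crt$ by \eqref{c0} and \eqref{mismatch}.
\end{itemize}
So the maximum is interior. Put $X=D^2u(x)$ and $Y=R_\zeta^TD^2u(y)R_\zeta$. Since $R_\zeta\in G$, we have $Y\in\Gamma$ and
\begin{equation}\label{err2}
S_k(X)/S_k(Y)=\psi(x)/\psi(y)\le1+Cr^{\alpha/2}h^\alpha.
\end{equation}
Varying $x$ with $\zeta$ fixed gives
\[
Y-X\le C|\zeta|I+K\omega(h)\Big(\omega'(t)D^2W+\frac{\omega''(t)}r\nabla W\otimes\nabla W\Big).
\]
For large $K$ this means
\begin{equation}\label{decomp}
X=Y+P+K\omega(h)\omega'(t)Z_0,\qquad P\ge\frac{cKh\,t^{\theta-1}}r\,\nabla W\otimes\nabla W.
\end{equation}

\emph{Case 1: $t\le h^{1-2\theta}$.} Here $ht^{\theta-1}\ge h^{3\theta}$. Also $|\nabla W|\ge c$ and $\tr Y\le NM=NL/r$. Lemma \ref{gain} with $a=I$ and $p=\nabla W/|\nabla W|$ gives
\begin{equation}\label{gain2}
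S_k(X)/S_k(Y)\ge1+ch^{3\theta}/L.
\end{equation}

\emph{Case 2: $t>h^{1-2\theta}$.} For $e\in T$ let
\[
p_e=R_\zeta^T\frac{d}{d\lambda}\Big|_{\lambda=0}g_{\zeta+\lambda e}(x)=e+O(\sqrt r\,|e|).
\]
Suppose $\|e\|=1$, so that $|e|\le\sqrt r$ and $|e''|\le r$. Replace $\zeta$ by $\zeta+\lambda e$ and keep $x$ fixed. Then $y$ moves with velocity $R_\zeta p_e$ and acceleration $O(r)$. Since $\nabla w$ and $D^2\varphi$ are bounded and $t>h$,
\begin{equation}\label{yalone}
Y(p_e,p_e)\le Cr+Kr\,\omega(t)\,\pt_e^2\big(\omega(\|\zeta\|)\big)\le CKrt/h.
\end{equation}
Now take $e=\zeta/h$ and $p=p_e=e+O(r)$. The first inequality in \eqref{yalone} becomes
\[
Y(p,p)\le Cr-cKrth^{\theta-1}.
\]
Make the same variation of $\zeta$, but keep $y$ fixed. Then $x=g_{\zeta+\lambda e}^{-1}(y)$ moves with velocity $-p$ and acceleration $O(r)$. Since $|\nabla'W|\le C\sqrt r$, we have $\nabla W\cdot p=O(r)$. So $t$ has bounded first and second derivatives in $\lambda$. As $\omega''\le0$, we get
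\[
-X(p,p)\le Cr+Kr\frac{d^2}{d\lambda^2}\Big(\omega(h+\lambda)\,\omega(t(\lambda))\Big)\le CKr-cKrth^{\theta-1}.
\]
In the present case $th^{\theta-1}\ge\eta^{-\theta}$. So for small $\eta$,
\begin{equation}\label{drop}
(X-Y)(p,p)\ge cKrth^{\theta-1}.
\end{equation}

It remains to choose $a$. The vectors $p_e$, $e\in T$, form a real hyperplane whose unit normal is $e_N+O(\sqrt r)$. Let $V$ be the $\K$-hyperplane contained in it, so that $\Pi_V=\Pi'+O(\sqrt r)$. A vector of $V$ of length $\sqrt r$ has the form $p_e$ with $\|e\|\le C$. Hence \eqref{yalone} gives $\Pi_V\cdot Y\le CKt/h$. Further, $|\Pi_Vp|\le C\sqrt r$ and $|p-\Pi_Vp|\le Cr$. Therefore
\[
p\otimes p\le a:=Cr(\Pi_V+rI)\in\Gamma^*,\qquad a\cdot Y\le Cr\Big(\frac{Kt}h+L\Big)\le\frac{CKLrt}h.
\]
By \eqref{decomp}, \eqref{drop} and Lemma \ref{gain}, $S_k(X)/S_k(Y)\ge1+ch^\theta/L$. So \eqref{gain2} holds in this case too.

Since $3\theta<\alpha$, \eqref{err2} and \eqref{gain2} give $r^{\alpha/2}\ge c/L$. This is false for $M\ge M_0(L)$, and the claim follows.

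Apply the claim to $x=se_N$ with $s\le cr$. Then $y=\xi+s\nu(\xi)$, where $\xi=\xi(\zeta)$. We obtain $Q(\xi,s)-Q(0,s)\le C\|\xi\|$ for $\|\xi\|\le\eta$. For $\|\xi\|>\eta$ this holds because $Q$ is bounded. To get the reverse inequality, take $\xi$ as the base point. The norm of $-\xi$ at that base point is at most $C(\|\xi\|+|\xi|^2/r)$, which is at most $C\|\xi\|$ when $\|\xi\|\le1$.
\end{proof}

\section{The second order normal derivatives}

We first show that the tangential Hessian stays away from the boundary of its cone. This is the only place where the continuity of the third derivatives of $\rho$ and $\varphi$ is used.

\begin{lem}\label{margin}
There is a controlled constant $c_1>0$ such that $\mu(D^2\varphi+\tau D^2d,\nu)\ge c_1$ on $\pt\Omega$.
\end{lem}

\begin{proof}
On tangent spaces, $-D^2d=D^2\rho/|\nabla\rho|$. Hence
\begin{equation}\label{levi}
\mu(-D^2d,\nu)\ge c\qquad\text{on }\pt\Omega.
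\end{equation}
Let $c_0>0$ be a controlled lower bound for $\psi$. Let $v$ be the solution given by Theorem \ref{smooth} with right-hand side $c_0$, and put $\bar\tau=(v-\varphi)_\nu$. Then $|\bar\tau|\le C$. Also $u\le v$, so $\tau\le\bar\tau$. By \eqref{levi} and the superadditivity of $\mu$, it is enough to bound from below
\[
\mu_0=\min_{\pt\Omega}\mu(D^2\varphi+\bar\tau D^2d,\nu).
\]
This number is positive by \eqref{tang} and Lemma \ref{alg}(a).

Take a minimum point as the base point. Choose $a_0\ge0$ of trace one such that $\mu(X,e_N)\le a_0\cdot X$ for all $X$, with equality at $X=(D^2\varphi+\bar\tau D^2d)(0)$. For $x$ near $0$ put
\[
a(x)=R(\nu(x))\,a_0\,R(\nu(x))^T,\qquad\tau^*(x)=\frac{a\cdot D^2\varphi-\mu_0}{-a\cdot D^2d},
\]
with $R$ as in the proof of Proposition \ref{mixed}. Then $\mu(X,\nu(x))\le a(x)\cdot X$. By \eqref{levi}, the denominator of $\tau^*$ is at least $c$ near $0$. On $\pt\Omega$ we have $\bar\tau\le\tau^*$, with equality at $0$.

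The function $\tau^*$ is $C^1$, and its gradient has a controlled modulus of continuity. Let $\lambda$ be its affine Taylor polynomial at $0$. For each $\varepsilon\in(0,1)$ there is a controlled $r_\varepsilon>0$ such that for $|x|\le r_\varepsilon$,
\begin{equation}\label{lam}
\bar\tau\le\lambda+\varepsilon|x|\quad\text{on }\pt\Omega,\qquad\mu(D^2\varphi+\lambda D^2d,\nu)\le\mu_0+C\varepsilon|x|.
\end{equation}

Extend $d$ from the collar to a $C^3$ function on $\Om$, and put $h_0=\varphi+\lambda d$. Let $s>0$. By \eqref{lam} and the inequality $|x|\le s+|x|^2/s$,
\begin{equation}\label{vN}
\pt_N(v-h_0)\le\varepsilon s+(\varepsilon/s+C_\varepsilon)W
\end{equation}
on all of $\pt\Omega$. Let $\mathcal L=F'(D^2v)\cdot D^2$ and $\mathcal T=\tr F'(D^2v)$. Then
\[
\mathcal L\pt_Nv=0,\qquad|\mathcal L\pt_Nh_0|\le C\mathcal T,\qquad\mathcal LW\le-\mathcal T.
\]
After enlarging $C_\varepsilon$, the maximum principle gives \eqref{vN} throughout $\Omega$.

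Let $s\le\min\{r_\varepsilon,\varepsilon,\varepsilon/C_\varepsilon\}$ be small, and let $U=\Omega\cap\{W<s^2\}$. In $U$ we have $|x|\le s$ and $d\le Cs^2$. Integrating \eqref{vN} from the boundary in the direction $e_N$, we get $v-h_0\le C_1\varepsilon sd$ on $\overline U$. Hence
\[
h=h_0+\varepsilon\big((C_1+1)W/s-s\big)d
\]
satisfies $v\le h$ on $\pt U$. In $U$ we have $|D^2h|\le C\varepsilon/s$, while on $\nu(x)^\perp$,
\[
D^2h=D^2\varphi+\lambda D^2d+O(\varepsilon s).
\]
By \eqref{lam} and Lemma \ref{alg}(c), at any point of $U$ where $D^2h\in\Gamma$,
\[
S_k(D^2h)\le C_2\frac\varepsilon s(\mu_0+\varepsilon s).
\]
Here $C_2$ does not depend on $\varepsilon$ or $s$. Fix $\varepsilon$ with $C_2\varepsilon^2<c_0/2$, and then fix $s$.

Suppose that $\mu_0\le\varepsilon s$. Then $v-h$ has no interior maximum in $U$, since at such a point $D^2h\in\Gamma$ and $S_k(D^2h)\ge c_0$. Thus $v\le h$ in $U$. Comparing normal derivatives at $0$ gives $\bar\tau(0)\le\bar\tau(0)-\varepsilon s$, which is absurd. Hence $\mu_0>\varepsilon s$.
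\end{proof}

Lemma \ref{reduce} needs information at every distance from the boundary. We therefore estimate the normal difference quotients, and not only $u_{\nu\nu}$.

\begin{prop}\label{normal}
For every sufficiently small $\delta>0$ there is $M_1(\delta)$ such that, if $M\ge M_1(\delta)$, then
\[
|Q(\xi,s)-\tau(\xi)|\le\delta Ms\qquad(\xi\in\pt\Omega,\ 0<s\le s_0).
\]
\end{prop}

\begin{proof}
We prove this at the base point. Put $\tau_0=\tau(0)$. Suppose that for some $s$ and some choice of sign,
\begin{equation}\label{bad}
\pm\big(Q(0,s)-\tau_0\big)>\delta Ms.
\end{equation}
Then $\delta Ms\le C$. Take $L=\delta^{-3}$, so that $1/r=\delta^3M$ and $s/r\le C\delta^2$. For small $\delta$ and large $M$, Proposition \ref{mixed} applies at all heights up to $s$.

Fix $\sigma=\min\{1/16,\,c_1/8\}$ and define
\[
b=\frac{sd+d^2}r-\sigma r\|x\|^2,\qquad U=\{x\in\Omega:\ d<s,\ \sigma r\|x\|^2<4Ms^2\}.
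\]
Let $x=\xi+t\nu(\xi)\in\overline U$. Then $\|x\|\le C\delta^{3/2}Ms$, and so
\begin{equation}\label{size}
\|\xi\|\le\|x\|+Cs/r\le C\delta^{3/2}Ms,\qquad|x|^2/r\le\|x\|^2\le C\delta.
\end{equation}
For small $\delta$, Proposition \ref{mixed} gives
\begin{equation}\label{flat}
|Q(\xi,t)-Q(0,t)|\le\tfrac12\delta Ms.
\end{equation}

We check that $\pm(w-\tau_0d)\ge b$ on $\pt U$.
\begin{itemize}
\item Where $d=0$, we have $b\le0$ and $w=0$.
\item Where $d=s$, we have $b\le2\delta^3Ms^2$, while $\pm(w-\tau_0d)\ge\frac12\delta Ms^2$ by \eqref{bad} and \eqref{flat}.
\item On the rest of $\pt U$, we have $b\le-2Ms^2$. Taylor's formula gives $|Q(0,t)-\tau_0|\le Mt$ for large $M$, so $|w-\tau_0d|\le2Ms^2$ by \eqref{flat}.
\end{itemize}

Next we compute $D^2b$ in $U$. We have $r\|x\|^2=|x'|^2+|x''|^2/r$ and $2\nu\otimes\nu\ge e_N\otimes e_N-C|x|^2I$. So \eqref{size} gives
\[
D^2b\ge-(C\delta+2\sigma)I+\frac1r\big(e_N\otimes e_N-2\sigma\Pi''\big).
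\]
Since $\cH(\Pi'')=m\,\cH(e_N\otimes e_N)$ and $2\sigma m\le\frac12$, it follows that
\begin{equation}\label{Hb}
\cH(D^2b)\ge\cH\Big(-(C\delta+2\sigma)I+\frac1{2r}\,e_N\otimes e_N\Big).
\end{equation}

Suppose that the sign in \eqref{bad} is $+$. Put $X_0=(D^2\varphi+\tau_0D^2d)(0)$. For small $\delta$ and large $M$, \eqref{Hb} gives
\[
\cH\big(D^2(\varphi+\tau_0d+b)\big)\ge\cH\Big(X_0-\frac{c_1}2I+\frac1{2r}\,e_N\otimes e_N\Big)\qquad\text{in }U.
\]
By Lemma \ref{margin} and Lemma \ref{alg}(b), for large $M$ the function $\varphi+\tau_0d+b$ is admissible in $U$, with $S_k>\sup\psi$. Hence it lies below $u$ in $U$.

Suppose that the sign is $-$. Taking the trace in \eqref{Hb}, we get for large $M$
\[
\Delta(\varphi+\tau_0d-b)\le C-\frac1{2r}<0<\Delta u.
\]
Hence $\varphi+\tau_0d-b$ lies above $u$ in $U$.

In both cases $\pm(w-\tau_0d)\ge b$ in $U$. At $x=te_N$ with $t\to0$, the left side is $O(t^2)$ and the right side is $st/r+O(t^2)$. This is a contradiction.
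\end{proof}

\begin{thm}\label{c2}
We have $M\le C$.
\end{thm}

\begin{proof}
Let $\delta$ be small, $L=\delta^{-3}$, and $M\ge\max\{M_0(L),M_1(\delta)\}$. Take any base point, and let $y=\xi+s\nu(\xi)$ lie in the collar. Then $|\xi|+s\le C|y|$. By Propositions \ref{normal} and \ref{mixed},
\[
|w(y)-\tau(0)d(y)|\le\delta Ms^2+C\|\xi\|s\le C\delta M|y|^2.
\]
The function $\varphi+\tau(0)d$ has bounded second derivatives, and it has the same value and gradient as $u$ at $0$. Hence
\[
|u(y)-u(0)-\nabla u(0)\cdot y|\le(C\delta M+C)|y|^2.
\]
Outside the collar this holds by Lemma \ref{grad}. Fix $\delta$ with $C\delta\le\delta_0/2$. Then either $M$ is below a controlled constant, or \eqref{taylor} holds and Lemma \ref{reduce} applies.
\end{proof}

\section{Construction of the solution}

We use the boundary Schauder estimate of Safonov \cite{Saf} in the following form. Let $\widetilde F$ be concave and uniformly elliptic on all symmetric matrices, with $\widetilde F(0)=0$. There is $\beta_0>0$, depending only on $N$ and the ellipticity constants, such that for $0<\beta\le\beta_0$ every smooth solution of $\widetilde F(D^2u)=g$ in a bounded $C^{2,\beta}$ domain, with $u=\varphi$ on the boundary, satisfies
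\[
\|u\|_{C^{2,\beta}(\Om)}\le C\big(\|u\|_{C^0}+\|g\|_{C^\beta(\Om)}+\|\varphi\|_{C^{2,\beta}(\Om)}\big).
\]

\begin{prop}\label{c2a}
In the setting of Section 3, $\|u\|_{C^{2,\alpha}(\Om)}\le C$.
\end{prop}

\begin{proof}
By Theorem \ref{c2}, $D^2u$ takes values in a fixed compact convex set $\mathcal K\subset\Gamma$. As in \cite{YW}, we extend $F$ from this set, by
\[
\widetilde F(X)=\min_{Y\in\mathcal K}F'(Y)\cdot X.
\]
This function is concave and uniformly elliptic, and it equals $F$ on $\mathcal K$. So $\|u\|_{C^{2,\beta}(\Om)}\le C$ for some $\beta\in(0,\alpha]$.

To reach the exponent $\alpha$ we freeze the coefficients. For $x_0\in\Om$ put $g=F'(D^2u(x_0))\cdot D^2u$. On $B_t(x_0)\cap\Omega$, the mean value formula for $F(D^2u)=\psi^{1/k}$ gives
\[
[g]_\alpha\le C+Ct^\beta[D^2u]_{\alpha;\Omega}.
\]
The linear Schauder estimates \cite[Chapter 6]{GT}, scaled to $B_t(x_0)$, now give
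\[
[D^2u]_{\alpha;B_{t/2}(x_0)\cap\Omega}\le Ct^\beta[D^2u]_{\alpha;\Omega}+C_t,
\]
with $C$ independent of $t$. Pairs of points at distance at least $t/2$ contribute at most $C_t$ to $[D^2u]_{\alpha;\Omega}$. Take the supremum over $x_0$, choose $t$ small, and absorb the first term, which is finite because $u$ is smooth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that the data are smooth. Consider \eqref{DP} with right-hand side $1-t+tf$, $0\le t\le1$. It is solvable at $t=0$ by Theorem \ref{smooth}. The set of $t$ for which it has a smooth admissible solution is open, because the linearized operator is elliptic with a nonpositive coefficient of order zero. This set is closed by Proposition \ref{c2a} and linear regularity theory. So there is a smooth solution at $t=1$.

In general, extend $\varphi$ to a $C^3$ function on $\R^N$. Extend $f$ by composing it, in the variable $x$, with a Lipschitz retraction of a neighbourhood of $\Om$ onto $\Om$. Mollify $\rho$, $\varphi$ and $f$. This gives smooth strictly $k$-pseudoconvex domains $\Omega_j\to\Omega$, smooth functions $\varphi_j$, and smooth positive functions $f_j$ which are nondecreasing in $u$. All the quantities listed at the start of Section 3 are controlled uniformly in $j$. By Proposition \ref{c2a}, the solutions $u_j$ are bounded in $C^{2,\alpha}(\overline{\Omega_j})$, and their Hessians lie in a fixed compact subset of $\Gamma$. Extend them to $\R^N$ with bounded $C^{2,\alpha}$ norms. A subsequence converges in $C^2(\Om)$ to an admissible solution $u\in C^{2,\alpha}(\Om)$.

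Finally, let $u_1$ and $u_2$ be two admissible solutions. On the set $\{u_1>u_2\}$ we have $F(D^2u_1)\ge F(D^2u_2)$. So there $u_1-u_2$ is a subsolution of a linear uniformly elliptic equation without lower order terms. By the maximum principle this set is empty. By symmetry, $u_1=u_2$.
\end{proof}

Corollary \ref{cor} is the case $k=n$ with $\K=\HH$ or $\C$.

\end{document}
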